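\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\bu}{\mathbf u}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
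\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\title{Local law and Poisson statistics for random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the bulk local semicircle law on the optimal scale for random band
matrices with smooth entry distributions, in every dimension and for every band
width $W\to\infty$. No relation between $W$ and the size $N$ of the matrix is
required. We also show that the expected density of states agrees with the
semicircle density up to $W^{-c}$ on arbitrarily short intervals, uniformly in
$N$. Together with the localization theorem of Drogin, our estimates give Poisson
statistics at every fixed bulk energy for one-dimensional real band matrices with
$1\ll W\le N^{1/2-\tau}$. The exponent $1/2$ is optimal. The proof reduces a band
matrix to a mean-field matrix with an arbitrary expectation, which we analyse
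below its eigenvalue spacing.
\end{abstract}

\section{Introduction}

\subsection{Overview}
Let $H$ be an $N\times N$ Hermitian random matrix whose spectrum has width of
order one. Its Green function $G(z)=(H-z)^{-1}$ at $z=E+\ii\eta$ describes the
roughly $N\eta$ eigenvalues within distance $\eta$ of $E$. A \emph{local law on
the optimal scale} says that their density is the macroscopic one as soon as
$N\eta$ is large. For Wigner matrices such a law goes back to Erd\H os, Schlein
and Yau \cite{ESY}. He, Knowles and Rosenthal \cite{HKR} derived the underlying
self-consistent equation for general mean-field matrices, with no restriction on
the expectation. They deduced the local law for deformed Wigner matrices under
deterministic regularity conditions.

The standard model beyond the mean-field class is the \emph{random band matrix}.
Its rows are indexed by a $d$-dimensional lattice, and $H_{xy}$ vanishes unless
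$|x-y|=O(W)$. For $d=1$ it was conjectured in \cite{CMI,FM} that there are two
phases.
\begin{enumerate}
\item[(A)] If $W\gg\sqrt N$, the bulk eigenvectors are delocalized and the
eigenvalues have Wigner--Dyson statistics.
\item[(B)] If $W\ll\sqrt N$, the bulk eigenvectors are localized and the
eigenvalues have Poisson statistics.
\end{enumerate}
Part (A), together with the local law on the optimal scale, was proved for
$W\ge N^{1/2+\tau}$ by Yau and Yin \cite{YY} and by Erd\H os and Riabov \cite{ER}.
For Gaussian models with $d\ge2$ and $W\ge N^\tau$, see \cite{DYYY2,DYYY3}. The
statement about eigenvectors in (B) was proved by Drogin \cite{Dro}, after a series
of results for narrower bands \cite{Sch,PSSS,CS,CPSS}.

Localization does not by itself give the statement about eigenvalues in (B). One
also has to know the expected number of eigenvalues in a given interval of length
$1/N$. The usual proofs of local laws cannot supply this number, because they
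control the trace of $G$ by showing that its entries concentrate. The entries do
concentrate for $\eta\gg W^{-d}$ \cite{EKYY}, and on smaller scales in the regimes
just mentioned. In the localized phase, however, they stop doing so at
$\eta\approx W^{-2}$, which is far above $1/N$.

In this paper we prove a local law by an argument that works equally well for
localized and delocalized eigenvectors. For band matrices with smooth entries we
obtain the following results in the bulk of the spectrum.
\begin{enumerate}
\item In every dimension, the expected density of states is within $W^{-c}$ of the
semicircle density on all scales, uniformly in $N$ (Theorem \ref{thm:law} (i)).
\item In every dimension and for every $N$, the local semicircle law holds on
intervals that contain $W^\eps$ eigenvalues (Theorem \ref{thm:law} (ii)).
\item For the standard real model with $d=1$ and $1\ll W\le N^{1/2-\tau}$, the
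eigenvalues near any fixed energy converge to a Poisson process whose intensity is
the semicircle density (Theorem \ref{thm:poisson}).
\end{enumerate}

To our knowledge, a statement like the first was previously available only for
complex Gaussian matrices with a special variance profile. It was proved by
supersymmetry for $d=3$ in \cite{DPS}, for $d=2$ in \cite{DL}, and for $d=1$ in
\cite{SS}, with better error terms than ours. For Hermitian Wigner matrices it is
due to Maltsev and Schlein \cite{MS}. The closest predecessors of the third result
are the work of Brodie and Hislop \cite{BrH} on fixed $W$ and that of Hislop and
Krishna \cite{HK}. The latter treats Gaussian entries and $W=N^\alpha$ with
$\alpha<1/7$. It shows that, at almost every energy, the eigenvalue counts have
nontrivial Poisson distributed limit points.

We end this overview with a description of the proof. Let $B$ be a cube of side
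$W$, so that it has $n=W^d$ sites. At a real energy $E$, the Schur complement of
$H-E$ onto $B$ has the form $X=V+T$. Here $V$ is an $n\times n$ mean-field matrix
and $T$ is independent of $V$. The density of states of $H$ on $B$, on an
arbitrarily fine scale, is the density of the eigenvalues of $X$ at the origin. We
are thus in the situation of \cite{HKR}, with the rest of the lattice playing the
role of the expectation. This expectation is unbounded, and we have to go below the
eigenvalue spacing of $X$. There are three ingredients.
\begin{enumerate}
\item We prove that the self-consistent equation forgets an arbitrary boundary
condition within distance $W(\log n)^2$. This gives a rough law for $X$, on the
scale $n^{-1/15}$, however large the lattice is.
\item We carry this law below the eigenvalue spacing of $X$ with a polynomial
error. To do so, we derive an approximate differential equation with constant
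coefficients from an averaged ratio of characteristic polynomials; see
\eqref{eq:pde}.
\item The second step remains valid under a slowly varying weight. Taking the
weight to be a power of the error in the local law gives a recursive moment bound.
\end{enumerate}
In the first step, the use of positivity together with a rotation of phases comes
from the stability theory of Ajanki, Erd\H os and Kr\"uger \cite{AEK}. The second
step rests on loop equations. These were used to prove local laws in \cite{BMP},
and the principle that they determine microscopic statistics is due to Bourgade and
Huang \cite{BH}. The recursive moment bound of the third step is modelled on
\cite{HKR}. For Poisson statistics we follow the scheme of Minami \cite{Min}. The
Wegner and Minami estimates that we prove on the way have sharper Gaussian
counterparts in \cite{APSSS,PSSS}.

\subsubsection*{Conventions}
Self-adjoint matrices are either all real symmetric ($\beta=1$) or all complex
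Hermitian ($\beta=2$). The large parameter is $n$, which we assume to exceed a
constant. Constants may depend on quantities declared fixed, but never on $n$ or
$N$. We write $\|Y\|_p$ for the $L^p$ norm of a random variable, and $\|Y\|$ and
$\|Y\|_{\HS}$ for the operator and Hilbert--Schmidt norms of a matrix. For a set
$B$ of indices, $Y_B$ is the principal submatrix and $\one_B$ is the coordinate
projection.

\subsection{Basic definitions}
Fix a constant $K\ge1$.

\begin{definition}
A random variable in $\R$ or $\C$ is \emph{smooth} if it has a density $e^{-U}$
with $U\in C^2$ and $\sup\|\nabla^2U\|\le K$. For the off-diagonal entries of a
complex Hermitian matrix we mean a density on $\C$.
\end{definition}

Examples are the Gaussian and logistic laws, and the sum of any bounded variable
and an independent Gaussian. We use the moment form of stochastic domination.

\begin{definition}
For a random variable $Y$ and a deterministic $\phi\ge0$, we write $Y\prec\phi$ or
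$Y=O_\prec(\phi)$ if $\|Y\|_p\le C_{p,\eps}n^\eps\phi$ for all $p\ge1$ and
$\eps>0$, uniformly in all parameters that are not fixed. An event holds
\emph{with high probability} if its complement has probability $O(n^{-D})$ for
every fixed $D$.
\end{definition}

The relation $\prec$ is stable under products, sums and integrals. It implies that
$|Y|\le n^\eps\phi$ with high probability for each $\eps>0$. The converse holds if
$Y\prec n^C\phi$ for some constant $C$.

\subsection{Mean-field matrices with arbitrary expectation}

\begin{assumption}\label{ass:mf}
We have $X=V+T$, where $V$ and $T$ are self-adjoint $n\times n$ matrices. The
variables $(\sqrt n\,V_{xy})_{x\le y}$ are independent and smooth. The matrix $T$
is an arbitrary function of a random element $\omega$ that is independent of $V$.
\end{assumption}

We measure energies in units of $1/n$ and define
\[
s(z):=\tr(nX-z)^{-1}.
\]
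A \emph{weight} is a bounded function $\Psi(V,\omega)$ that is $C^1$ in $V$ with
bounded gradient. We put
\[
\Psi':=\sup_{|\bu|=1}\Big|\frac{\dd}{\dd t}\Big|_{t=0}
\Psi(V+t\bu\bu^*/n,\omega)\Big|.
\]

\begin{theorem}[Local law below the eigenvalue spacing]\label{thm:mf}
There are absolute constants $c_0\in(0,1/12]$ and $C_0\ge1$ such that the
following holds under Assumption \ref{ass:mf}.
\begin{enumerate}
\item[(i)] We have $s(z)\prec1$ for $\im z\ge1$.
\item[(ii)] Let $m\in\C$ be deterministic, with $|m|+1/\im m=O(1)$ and $\im m>0$.
Suppose that
\begin{equation}\label{eq:rough}
s(n\zeta)-m\prec|\zeta|+\frac{n^{-1/10}}{\im\zeta}
\qquad(\zeta\in\C_+,\ |\zeta|\le1).
\end{equation}
Fix $q>1$. Then for every $R\in[2,n^{c_0}]$ and every weight $\Psi$,
\begin{equation}\label{eq:mf}
\E\big[(s(\ii/R)-m)\Psi\big]\prec R^{-1}\|\Psi\|_q+R^{C_0}\|\Psi'\|_q .
\end{equation}
\end{enumerate}
\end{theorem}

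\subsection{Application to band matrices}
Fix $d\ge1$. Let $\T:=(\mathbb Z/L\mathbb Z)^d$, with the periodic $\ell^\infty$
distance $|x-y|$. Let $W<L/2$ be an integer, and set $N:=L^d$ and $n:=W^d$.

\begin{assumption}\label{ass:band}
The matrix $H=(H_{xy})_{x,y\in\T}$ is self-adjoint. Its entries are centred and
independent up to the symmetry. With $S_{xy}:=\E|H_{xy}|^2$, the following hold.
\begin{enumerate}
\item[(i)] $\sum_yS_{xy}=1$ for all $x$, and $S_{xy}=0$ if $|x-y|>KW$.
\item[(ii)] $\|\sqrt n\,H_{xy}\|_p\le C_p$ for all $p$.
\item[(iii)] If $|x-y|\le W$, then $S_{xy}\ge(Kn)^{-1}$ and $\sqrt n\,H_{xy}$ is
smooth.
\end{enumerate}
\end{assumption}

Let $\cN(I)$ be the number of eigenvalues of $H$ in $I$. For $|E|<2$ define
\[
m(E):=\frac{-E+\ii\sqrt{4-E^2}}2,\qquad\varrho(E):=\frac1\pi\im m(E).
\]

\begin{theorem}[Local law for arbitrary band width]\label{thm:law}
There is an absolute constant $c>0$ such that the following holds under Assumption
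\ref{ass:band}. Fix $\tau>0$, and let $I\subset[-2+\tau,2-\tau]$ be an interval.
\begin{enumerate}
\item[(i)] Whatever the length of $I$,
\[
\E\,\cN(I)=N\int_I\varrho(E)\,\dd E+O\big(n^{-c}N|I|\big).
\]
\item[(ii)] If $N|I|\ge1$, then
\[
\cN(I)=N\int_I\varrho(E)\,\dd E
+O_\prec\Big(\big(n^{-c}+(N|I|)^{-c}\big)N|I|\Big).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The estimates are uniform in $L$, so one may let $L\to\infty$ at fixed large $W$.
Some regularity of the entries is necessary in (i), since for discrete entries the
measure $\E\,\cN$ has atoms. The exponent $c$ given by our proof is small and
certainly not optimal.
\end{remark}

\begin{theorem}[Poisson statistics]\label{thm:poisson}
Let $d=1$, and let $H$ be the real symmetric matrix
\[
H_{xy}=(2W+1)^{-1/2}\,\chi_{xy}\,\one(|x-y|\le W).
\]
Here the $\chi_{xy}$ are, up to the symmetry, independent copies of a fixed smooth
variable with mean zero, variance one, and finite moments of all orders. Fix
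$\tau>0$ and $E\in(-2,2)$. If $W\to\infty$ and $W\le N^{1/2-\tau}$, then
\[
\sum_{k=1}^N\delta_{N\varrho(E)(\lambda_k(H)-E)}
\]
converges in distribution, for the vague topology, to the Poisson process of
intensity one on $\R$.
\end{theorem}

\begin{remark}
The band width may diverge arbitrarily slowly. We use the special form of $H$ only
to quote the localization bound of \cite{Dro}, stated as Proposition
\ref{prop:loc} below. The conclusion holds for every one-dimensional matrix that
satisfies Assumption \ref{ass:band} and this bound. Theorems \ref{thm:mf} and
\ref{thm:law} do not use localization. We do not identify the local statistics in
the critical window $W=N^{1/2+o(1)}$.
\end{remark}

\section{Preliminaries}

\paragraph{Poisson kernel and Ward identity.}
Let $P_\eta(t):=\eta/(\pi(t^2+\eta^2))$. A bounded harmonic function $f$ on $\C_+$
that is continuous up to $\R$ satisfies the Poisson formula
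$f(E+\ii\eta)=\int P_\eta(t-E)f(t)\,\dd t$. A nonnegative harmonic function
satisfies $f(\ii\kappa)\le f(\ii)/\kappa$ for $0<\kappa\le1$.

Let $Y$ be self-adjoint, let $Z$ be diagonal with $\im Z\ge0$, and let
$G=(Y-Z)^{-1}$. Then
\begin{equation}\label{eq:ward}
\im G=G(\im Z)G^*=G^*(\im Z)G .
\end{equation}
In particular, $\im Z\ge\eta\one_B$ implies $\|G_B\|\le1/\eta$.

\paragraph{Schur complements.}
We write $\Sigma_B(Y):=Y_B-Y_{BB^c}(Y_{B^c})^{-1}Y_{B^cB}$. The kernels of $Y$ and
$\Sigma_B(Y)$ have the same dimension, and $(Y^{-1})_B=\Sigma_B(Y)^{-1}$. If $Y$ is
self-adjoint and $\nu(Y)$ is its number of negative eigenvalues, then
\begin{equation}\label{eq:inertia}
\nu(Y)=\nu(Y_{B^c})+\nu(\Sigma_B(Y)).
\end{equation}
For fixed spectral parameters, all random matrices inverted below are almost surely
invertible. Indeed, their determinants are nonzero polynomials in the diagonal
entries, which have densities. The same argument applied to the discriminant shows
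that their eigenvalues are almost surely simple.

\paragraph{The force.}
For the rest of this section and in Section \ref{sec:mf} we work under Assumption
\ref{ass:mf}. Write the density of $V$ as $e^{-\cU(V)}$. Define the self-adjoint
matrix $\Xi$ by requiring that the derivative of $\cU$ in the direction $Y$ is
$\beta n\tr\Xi Y$. The Hessian of $\cU$ is bounded by $Kn$ in the Hilbert--Schmidt
metric, so that
\begin{equation}\label{eq:taylor}
\big|\cU(V+Y)-\cU(V)-\beta n\tr\Xi Y\big|\le\tfrac12Kn\|Y\|_{\HS}^2 .
\end{equation}
Let $\mu_1<\dots<\mu_n$ be the eigenvalues of $nX$, with normalized eigenvectors
$\bu_i$. We call
\[
\xi_i:=\langle\bu_i,\Xi\bu_i\rangle
\]
the \emph{force} on $\mu_i$. Recall that Lebesgue measure on self-adjoint matrices
is proportional to the product of $\prod_{i<j}|\mu_i-\mu_j|^\beta\dd\mu$ and Haar
measure for the eigenvectors.

\begin{lemma}\label{lem:force}
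\begin{enumerate}
\item[(i)] The moments of $\|\Xi\|$ are bounded uniformly in $n$.
\item[(ii)] Let $\cL_t:=e^{\cU(V)-\cU(V-t/n)}$. For bounded measurable $f$ we have
$\E f(V,\omega)=\E[f(V-t/n,\omega)\cL_t]$. There is a random variable $\cL\prec1$
such that $|\cL_t-1|\le|t|\cL$ for all $|t|\le1$.
\item[(iii)] With high probability, for all $i<j$,
\begin{equation}\label{eq:swap}
\xi_j-\xi_i\le\frac{K(\mu_j-\mu_i)}n+\frac{(\log n)^2}{\mu_j-\mu_i}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that, for each $\omega$, the map $V\mapsto V+Y(V,\omega)$ preserves
Lebesgue measure. Then $\E e^{\cU(V)-\cU(V+Y)}=1$, and \eqref{eq:taylor} gives
\begin{equation}\label{eq:exp}
\E\exp\big(-\beta n\tr\Xi Y-\tfrac12Kn\|Y\|_{\HS}^2\big)\le1 .
\end{equation}
Taking $Y=t\bu\bu^*$ for a deterministic unit vector $\bu$, we obtain
$\mathbb P(|\langle\bu,\Xi\bu\rangle|\ge r)\le2e^{-nr^2/(2K)}$. A union bound over
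a $1/4$-net of the unit sphere proves (i).

The identity in (ii) is a change of variables. By \eqref{eq:taylor} we may take
$\cL:=\exp(2|\tr\Xi|+K)$. Its moments are bounded by \eqref{eq:exp} with $Y=t/n$.

For (iii), take $Y=n^{-1}(\mu_j-\mu_i)(\bu_i\bu_i^*-\bu_j\bu_j^*)$. The
corresponding map exchanges the eigenvectors $\bu_i$ and $\bu_j$, so it preserves
Lebesgue measure. Now \eqref{eq:exp} reads
\[
\E\exp\big(\beta(\mu_j-\mu_i)(\xi_j-\xi_i)-K(\mu_j-\mu_i)^2/n\big)\le1,
\]
and we conclude by Markov's inequality and a union bound.
\end{proof}

\paragraph{Loop equations.}
Let $\partial_i$ be the derivative in $\mu_i$, with the eigenvectors and $\omega$
held fixed. Then $\partial_i\cU=\beta\xi_i$, the matrix $(\partial_j\xi_i)$ has norm
at most $K/n$, and $|\partial_i\Psi|\le\Psi'$. For integrable functions
$F_1,\dots,F_n$ that are $C^1$ in $\mu$, integration by parts gives
\begin{equation}\label{eq:ibp}
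\E\sum_i\Big(\partial_iF_i+\beta\sum_{j\ne i}\frac{F_i}{\mu_i-\mu_j}
-\beta\xi_iF_i\Big)=0 .
\end{equation}
This holds whenever the sum is integrable, or is real and bounded above by an
integrable variable. Indeed, the conditional density of $\mu$ vanishes where two
eigenvalues meet, so there are no boundary terms. A cutoff at large $|\mu|$ is
removed by dominated or monotone convergence.

For a function $\phi$ on $\R$ put $D_\phi:=\sum_i\phi(\mu_i)\partial_i$. Taking
$F_i=\phi(\mu_i)F$ in \eqref{eq:ibp}, we get an identity
\begin{equation}\label{eq:loop}
\E[F\delta_\phi]=\E[D_\phi F],
\end{equation}
where $\delta_\phi$ is linear in $\phi$. For $\phi(\mu)=(\mu-z)^{-1}$ with
$z\notin\R$, symmetrizing the double sum gives
\begin{equation}\label{eq:delta}
\delta_\phi=\frac\beta2\Big(s(z)^2+2\sum_i\frac{\xi_i}{\mu_i-z}\Big)
+\Big(1-\frac\beta2\Big)s'(z).
\end{equation}

\section{Proof of Theorem \ref{thm:mf}}\label{sec:mf}

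\subsection{Preliminary estimates}
Let $\sigma_k(z):=\sum_i|\mu_i-z|^{-k}$. The next lemma contains part (i) of the
theorem.

\begin{lemma}\label{lem:apriori}
Let $z=t+\ii\kappa$ with $\kappa\ge1$. Then $\sigma_k(z)\prec\kappa^{1-k}$ for each
fixed integer $k\ge1$. If also $\kappa\le n$, then
\begin{equation}\label{eq:sce}
s(z)^2+2\sum_i\frac{\xi_i}{\mu_i-z}\prec\frac1\kappa .
\end{equation}
\end{lemma}

\begin{proof}
For $k\ge2$ we have $\sigma_k(z)\le\kappa^{1-k}\im s(z)$. For $k=1$, a dyadic
decomposition of $|\mu_i-z|$ gives
\[
\sigma_1(z)\le1+5\sum_{l\ge0:\,2^l\kappa\le n}\im s(t+\ii2^l\kappa).
\]
Fix an integer $p\ge2$ and let $M:=\sup_{\im z\ge1}\|s(z)\|_{2p}\le n$. Apply
\eqref{eq:loop} and \eqref{eq:delta} with $F=\bar s^{\,p}s^{p-2}$. This yields
\[
\E|s|^{2p}\le C_p\E\big[|s|^{2p-2}(\|\Xi\|\sigma_1+\sigma_2)+|s|^{2p-3}\sigma_3\big].
\]
By H\"older's inequality, $M^{2p}\le C_pM^{2p-2}(1+M\log n)$. Hence
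$M\le C_p\log n$, which proves the bounds on $\sigma_k$.

Next, write $\delta$ for \eqref{eq:delta}. Differentiating it, we find
\[
|D_\phi\delta|+|D_\phi\bar\delta|
\le C\big((|s|+\|\Xi\|)\sigma_3+n^{-1}\sigma_2+\sigma_4\big)\prec\kappa^{-2}.
\]
So \eqref{eq:loop} with $F=\delta^{p-1}\bar\delta^p$ gives
$\|\delta\|_{2p}^{2p}\prec\kappa^{-2}\|\delta\|_{2p}^{2p-2}$. Therefore
$\delta\prec1/\kappa$. Since $s'(z)\prec1/\kappa$, this proves \eqref{eq:sce}.
\end{proof}

\subsection{The force near the origin}
From now on we assume \eqref{eq:rough}. Set
\[
\eps_0:=n^{-1/30},\qquad\ell:=n\eps_0,\qquad\kappa_0:=n\eps_0^2,\qquad
\gamma:=-\re m,\qquad\theta(z):=2\sum_i\frac{\xi_i-\gamma}{\mu_i-z}.
\]
Let $\theta_{\rm far}$ be the part of the sum $\theta$ with $|\mu_i|>\ell$.

\begin{lemma}\label{lem:const}
We have
\begin{align}
\max_{i:\,|\mu_i|\le\ell}|\xi_i-\gamma|&\prec\eps_0,\label{eq:near}\\
\theta_{\rm far}(z)-|m|^2&\prec\eps_0&&(z\in\ii\R,\ |z|\le\kappa_0),\label{eq:far}\\
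s(\ii\kappa)-m&\prec\eps_0+1/\kappa&&(1\le\kappa\le\kappa_0).\label{eq:meso}
\end{align}
\end{lemma}

\begin{proof}
For $1\le\im z\le n$, the estimate \eqref{eq:sce} can be written as
\begin{equation}\label{eq:quad}
(s(z)-m)(s(z)-\bar m)+\theta(z)-|m|^2\prec1/\im z .
\end{equation}
At the three points $z=\ii\kappa_0$ and $z=\pm3\ell+\ii\kappa_0$, the hypothesis
\eqref{eq:rough} gives $s(z)-m\prec\eps_0$. At these points we therefore have
$\theta(z)-|m|^2\prec\eps_0$.

Take imaginary parts at $z=3\ell+\ii\kappa_0$, and put $p_j:=\im(\mu_j-z)^{-1}$.
The sum of the $p_j$ with $|\mu_j-3\ell|>\ell$ is at most
$2\kappa_0\sigma_2(3\ell+\ii\ell)\prec\eps_0$. Hence
\[
\sum_{\mu_j\in[2\ell,4\ell]}p_j=\im m+O_\prec(\eps_0),\qquad
\sum_{\mu_j\in[2\ell,4\ell]}p_j(\xi_j-\gamma)\prec\eps_0 .
\]
Fix $\eps>0$. With high probability, some $\mu_j\in[2\ell,4\ell]$ then satisfies
$\xi_j\ge\gamma-n^\eps\eps_0$. By \eqref{eq:swap}, every $i$ with $|\mu_i|\le\ell$
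satisfies $\xi_i\ge\gamma-2n^\eps\eps_0$. The window $[-4\ell,-2\ell]$ gives the
matching upper bound. This proves \eqref{eq:near}.

It follows that $(\theta-\theta_{\rm far})(\ii\kappa)\prec\eps_0$ for $\kappa\ge1$.
In particular, \eqref{eq:far} holds at $z=\ii\kappa_0$. On the imaginary axis,
\begin{equation}\label{eq:farder}
|\theta_{\rm far}^{(k)}(z)|\le C_k(1+\|\Xi\|)\,\sigma_2(\ii\ell)\prec1/\ell
\qquad(k\ge1),
\end{equation}
so \eqref{eq:far} holds for all $|z|\le\kappa_0$. Finally, \eqref{eq:meso} follows
from \eqref{eq:quad}, because $|s-\bar m|\ge\im m$ on $\C_+$.
\end{proof}

\subsection{A differential equation}
Let $2\le R\le n^{1/12}$, and write $\langle Y\rangle:=\E[Y\Psi]$. For $z\in\C$ and
$w\in\C_+$ define
\[
u(\mu):=\frac1{\mu-z},\qquad v(\mu):=\frac1{\mu-w},\qquad
[\phi]:=\sum_i\phi(\mu_i),\qquad a:=[u]+\gamma,\qquad b:=[v]+\gamma .
\]
The main objects of this subsection are
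\[
F:=e^{\gamma(w-z)}\prod_i\frac{\mu_i-z}{\mu_i-w},\qquad
\cZ(z,w):=\langle F\rangle,\qquad\cQ(z,w):=\langle F\,[uv]\rangle .
\]
The poles of $u$ are cancelled by the zeros of $F$, so $\cZ$ and $\cQ$ are
holomorphic on $\C\times\C_+$. We have $\partial_zF=-aF$, $\partial_wF=bF$, and
$u-v=(z-w)uv$. Therefore
\begin{equation}\label{eq:exact}
(\partial_z+\partial_w)\cZ=-(z-w)\cQ,\qquad\cQ(w,w)=\langle s'(w)\rangle .
\end{equation}
We work on the set
\[
\mathbf D:=\big\{(z,w)\in(\ii\R)^2:\ |z|\le\im w,\ R^{-1}\le\im w\le R^6\big\}.
\]
On $\mathbf D$, every factor of $F$ has modulus at most one. Each derivative of the
$i$th factor in $z$ and $w$ is bounded by a constant times a positive power of
$|v(\mu_i)|$. Also, $u(\mu_i)F$ is obtained from $F$ by replacing the $i$th factor
by $v(\mu_i)$. So for any derivative $\partial^\alpha$ in $(z,w)$ we have on
$\mathbf D$
\begin{equation}\label{eq:Fbound}
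|\partial^\alpha F|\le C_\alpha(1+\sigma_1(w))^{|\alpha|},\qquad
|\partial^\alpha(u(\mu_i)F)|\le C_\alpha|v(\mu_i)|(1+\sigma_1(w))^{|\alpha|}.
\end{equation}
Here $\sigma_1(w)\prec R$, and $\sigma_1(w)\prec1$ if $\im w\ge1$.

Put $\mathcal E:=\eps_0\|\Psi\|_q+\|\Psi'\|_q$. For holomorphic functions $f,g$ of
$(z,w)$, we write $f\approx g$ if every derivative of $f-g$, including that of
order zero, is $O_\prec(R^C\mathcal E)$ on $\mathbf D$, with $C$ depending only on
the order. This relation is preserved by differentiation and by multiplication by
$z-w$.

\begin{lemma}\label{lem:pde}
We have
\begin{equation}\label{eq:pde}
\partial_w(\partial_w-\partial_z)^2\cQ\approx0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda:=(\im m)^2=|m|^2-\gamma^2$, and define
\begin{align*}
\hat\delta_u&:=\tfrac\beta2(a^2+\lambda)+(1-\tfrac\beta2)[u^2],\\
\hat\delta_v&:=\tfrac\beta2(b^2+\lambda)+(1-\tfrac\beta2)[v^2],\\
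\hat\delta_{uv}&:=\tfrac\beta2(a+b)[uv]+(1-\tfrac\beta2)([u^2v]+[uv^2]).
\end{align*}
By \eqref{eq:delta} and linearity in $\phi$,
\[
\delta_u-\hat\delta_u=\tfrac\beta2(\theta(z)-|m|^2),\qquad
\delta_v-\hat\delta_v=\tfrac\beta2(\theta(w)-|m|^2),
\]
\[
\delta_{uv}-\hat\delta_{uv}=\beta\sum_i(\xi_i-\gamma)u(\mu_i)v(\mu_i).
\]
We claim that for $(\phi,Y)\in\{(u,1),(v,b),(uv,1)\}$,
\begin{equation}\label{eq:approxloop}
\big\langle F\big(Y\hat\delta_\phi-Y[\phi(u-v)]-D_\phi Y\big)\big\rangle\approx0 .
\end{equation}
To see this, apply \eqref{eq:loop} to $FY\Psi$, using $D_\phi F=F[\phi(u-v)]$. It
shows that the left-hand side equals
\[
\E[FYD_\phi\Psi]-\langle FY(\delta_\phi-\hat\delta_\phi)\rangle
\]
for $z\notin\R$, and hence for all $z$ by continuity. By \eqref{eq:Fbound}, the
first term and its derivatives are $O_\prec(R^C\|\Psi'\|_q)$. In the second term we
split the sum over $i$. For $|\mu_i|\le\ell$ we use \eqref{eq:near} and
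\eqref{eq:Fbound}. For $|\mu_i|>\ell$ we use \eqref{eq:Fbound}, \eqref{eq:far},
\eqref{eq:farder}, and the bound $\sum_{|\mu_i|>\ell}\mu_i^{-2}\prec1/\ell$. Both
parts and their derivatives are $O_\prec(R^C\eps_0\|\Psi\|_q)$. This proves
\eqref{eq:approxloop}.

We shall use the formulas
\begin{equation}\label{eq:dQ}
\partial_z\cQ=\langle F(-a[uv]+[u^2v])\rangle,\qquad
\partial_w\cQ=\langle F(b[uv]+[uv^2])\rangle .
\end{equation}

\emph{The case $\beta=2$.} By \eqref{eq:dQ}, the relation \eqref{eq:approxloop} for
$(uv,1)$ says that $(\partial_w-\partial_z)\cQ\approx0$. This implies
\eqref{eq:pde}.

\emph{The case $\beta=1$.} The three relations \eqref{eq:approxloop} read
\begin{align*}
\langle F(a^2-[u^2]+\lambda+2[uv])\rangle&\approx0,\\
\langle F(b^3+3b[v^2]+2[v^3]+\lambda b-2b[uv])\rangle&\approx0,\\
\langle F((a+b)[uv]-[u^2v]+3[uv^2])\rangle&\approx0 .
\end{align*}
By \eqref{eq:dQ}, the third says that
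$2\langle Fb[uv]\rangle\approx(3\partial_w-\partial_z)\cQ$. Moreover,
\[
\partial_z^2F=(a^2-[u^2])F,\qquad\partial_w^3F=(b^3+3b[v^2]+2[v^3])F .
\]
The first two relations therefore become
\begin{equation}\label{eq:system}
(\partial_z^2+\lambda)\cZ\approx-2\cQ,\qquad
(\partial_w^3+\lambda\partial_w)\cZ\approx(3\partial_w-\partial_z)\cQ .
\end{equation}

For a polynomial $\mathcal P$ in $\partial_z,\partial_w$, let $\dot{\mathcal P}$ be
its commutator $\mathcal P(z-w)-(z-w)\mathcal P$ with multiplication by $z-w$. The
map $\mathcal P\mapsto\dot{\mathcal P}$ is the derivation that sends $\partial_z$
to $1$ and $\partial_w$ to $-1$. If $\mathcal P\cZ\approx0$, then
$\mathcal P\cQ\approx0$ by \eqref{eq:system}, and $\mathcal P((z-w)\cQ)\approx0$ by
\eqref{eq:exact}. Thus
\begin{equation}\label{eq:rule}
\mathcal P\cZ\approx0\quad\Longrightarrow\quad\dot{\mathcal P}\cQ\approx0 .
\end{equation}
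By \eqref{eq:system}, this rule applies to
\[
\mathcal P_0:=2(\partial_w^3+\lambda\partial_w)
+(3\partial_w-\partial_z)(\partial_z^2+\lambda).
\]
We compute $\dot{\mathcal P}_0=-6\mathcal P_1$, where
$\mathcal P_1:=\partial_z^2-\partial_z\partial_w+\partial_w^2+\lambda$. So
$\mathcal P_1\cQ\approx0$. By \eqref{eq:system} again, the rule now applies to
$\mathcal P_2:=\mathcal P_1(\partial_z^2+\lambda)$, for which
\[
\dot{\mathcal P}_2=3(\partial_z-\partial_w)(\partial_z^2+\lambda)
+2\partial_z\mathcal P_1 .
\]
Hence $(\partial_w-\partial_z)(\partial_z^2+\lambda)\cQ\approx0$. Subtracting this
from $(\partial_w-\partial_z)\mathcal P_1\cQ\approx0$ gives \eqref{eq:pde}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mf} (ii)]
By \eqref{eq:Fbound}, all derivatives of $\cZ$ are $O_\prec(\|\Psi\|_q)$ on the
part of $\mathbf D$ where $\im w\ge1$. So \eqref{eq:exact} gives
\begin{equation}\label{eq:decay}
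\partial^\alpha\cQ(z,w)\prec\frac{\|\Psi\|_q}{|z-w|}
\qquad\big((z,w)\in\mathbf D,\ \im w\ge1,\ |z-w|\ge1\big).
\end{equation}
Let $(z,w)\in\mathbf D$ with $\im w\le R^6/2$. Integrate \eqref{eq:pde} from $w$ to
$\ii R^6$, and use \eqref{eq:decay} at the upper endpoint. We obtain
\[
(\partial_w-\partial_z)^2\cQ(z,w)\prec R^{-6}\|\Psi\|_q+R^C\mathcal E .
\]
For $\kappa\in[1/R,R]$, this is a bound on the second derivative of
\[
h(t):=\cQ(\ii\kappa-\ii t,\ii\kappa+\ii t),\qquad0\le t\le R^2 .
\]
By \eqref{eq:decay}, both $h(R^2/2)$ and $h(R^2)$ are $O_\prec(R^{-2}\|\Psi\|_q)$.
Since
\[
|h(0)-2h(R^2/2)+h(R^2)|\le R^4\sup|h''|,
\]
we conclude that
\[
\langle s'(\ii\kappa)\rangle=h(0)\prec R^{-2}\|\Psi\|_q+R^C\mathcal E .
\]
Now integrate over $\kappa\in[1/R,R]$ and use \eqref{eq:meso} at $\kappa=R$. This
gives
\[
\langle s(\ii/R)-m\rangle\prec R^{-1}\|\Psi\|_q+R^{C_0}\mathcal E
\]
for an absolute constant $C_0\ge1$. With $c_0:=1/(30(C_0+1))$ we have
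$R^{C_0}\eps_0\le R^{-1}$ for $R\le n^{c_0}$, and \eqref{eq:mf} follows.
\end{proof}

\section{Proof of Theorem \ref{thm:law}}

\subsection{Preliminary estimates}
We work under Assumption \ref{ass:band}. With a view to Section
\ref{sec:poisson}, we consider the more general matrix
\[
\cH:=(H+A)_\Gamma,
\]
where $\Gamma\subset\T$ and $A$ is any deterministic self-adjoint matrix. All
estimates are uniform in $\Gamma$ and $A$. A \emph{block} is a translate of
$\{1,\dots,W\}^d$. For a block $B\subset\Gamma$ and $E\in\R$, the matrix
$X_E:=\Sigma_B(\cH-E)$ satisfies Assumption \ref{ass:mf}, with $V=H_B$ and with
$\omega$ the remaining entries of $H$. Its function $s$ is
\[
s_E(\zeta)=\frac1n\tr\one_B(\cH-E-\zeta\one_B/n)^{-1}.
\]
Given $z=E_0+\ii\eta\in\C_+$, we also define for $\im\zeta\ge0$
\[
G(\zeta):=(\cH-z-\zeta\one_B/n)^{-1},\qquad
\alpha(\zeta):=\frac1n\im\tr\one_BG(\zeta)\ge0 .
\]
The Poisson formula in $\zeta$ and in $z$ gives, for $\kappa>0$,
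\begin{equation}\label{eq:twopoisson}
\alpha(\ii\kappa)=\int P_\kappa(t)\alpha(t)\,\dd t
=\int P_\eta(E-E_0)\im s_E(\ii\kappa)\,\dd E .
\end{equation}
By Theorem \ref{thm:mf} (i), $\alpha(\ii\kappa)\prec1+1/\kappa$, uniformly in $z$.
By \eqref{eq:ward} we also have $\alpha(\ii\kappa)\le n/\kappa$.

\begin{lemma}\label{lem:wegner}
Let $B\subset\Gamma$ be a block.
\begin{enumerate}
\item[(i)] If $Z$ is deterministic and diagonal with $\im Z\ge n^{-1}\one_B$, then
$n^{-1}\tr\one_B(\cH-Z)^{-1}\prec1$.
\item[(ii)] For every interval $I$ we have $\E\tr\one_B1_I(\cH)\prec n|I|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Z=Z'+\ii\one_B/n$. The quantity in (i) is rational in each entry of $Z'$,
and it is bounded by $n$ when $\im Z'\ge0$. By the Poisson formula it is an average
of its values at real $Z'$. A real $Z'$ can be absorbed into $A$, and then Theorem
\ref{thm:mf} (i) applies.

For (ii), Lemma \ref{lem:force} (ii) gives
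\[
\E\alpha(0)=\frac12\int_{-1}^1\E[\alpha(t)\cL_t]\,\dd t
\le\pi\E[(1+\cL)\alpha(\ii)]\prec1 .
\]
Now choose $E_0\in I$ and $\eta=|I|$, so that
$1_I(\lambda)\le2\eta\im(\lambda-z)^{-1}$.
\end{proof}

\subsection{Stability under arbitrary boundary conditions}
Given a block $B$, let $\Lambda_0$ and $\Lambda$ be the sets of sites of $\T$
within distance $W(\log n)^2$ and $W(\log n)^2+KW$ of $B$, respectively. The
following lemma is deterministic. No equation is imposed on
$\Lambda\setminus\Lambda_0$, and $g$ is not assumed to be close to $m$ anywhere.

\begin{lemma}\label{lem:stab}
Let $|E|\le2-\tau$ and $m=m(E)$. Let $g_x\in\C_+$ satisfy $|g_x|\le n$ for
$x\in\Lambda$. Suppose that for $x\in\Lambda_0$,
\begin{equation}\label{eq:qve}
-\frac1{g_x}=z_x+(Sg)_x,\qquad\im z_x\ge0,\qquad|z_x-E|\le\delta .
\end{equation}
Then $n^{-1}\sum_{x\in B}|g_x-m|\le C(\delta+n^{-1})$.
\end{lemma}

\begin{proof}
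Let $\vartheta\in(0,1]$ be a constant to be chosen. Put
$\chi_x:=e^{-\vartheta\dist(x,B)/W}$ on $\Lambda_0$ and $\chi_x:=0$ elsewhere. Let
$\varphi_x:=\chi_x(g_x-m)$ and $f_x:=|\varphi_x|$. Subtracting $-1/m=E+m$ from
\eqref{eq:qve}, we find on $\Lambda_0$
\begin{equation}\label{eq:phi}
\frac{\varphi_x}{mg_x}=(S\varphi)_x+e_x,\qquad
e_x:=\chi_x(z_x-E)+\sum_yS_{xy}(\chi_x-\chi_y)(g_y-m).
\end{equation}
Suppose that $S_{xy}\ne0$. If $y\in\Lambda_0$, then
$|\chi_x-\chi_y|\le C\vartheta\chi_y$. Otherwise
$\chi_x\le Ce^{-\vartheta(\log n)^2}$. Hence
\begin{equation}\label{eq:e}
|e_x|\le C\vartheta(Sf)_x+\delta\chi_x+C_\vartheta n^{-2}.
\end{equation}

Let $h:=\im g$. The imaginary part of \eqref{eq:qve} and Jensen's inequality give
$h_x/|g_x|^2\ge(Sh)_x\ge(S\sqrt h)_x^2$ on $\Lambda_0$. Since $S$ is symmetric, it
follows that
\begin{equation}\label{eq:schurtest}
\sum_{x,y}S_{xy}f_xf_y\le\sum_{x,y\in\Lambda_0}S_{xy}f_x^2\sqrt{h_y/h_x}
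\le\sum_{x\in\Lambda_0}\frac{f_x^2}{|g_x|}.
\end{equation}
Write $\varphi_x=f_x\psi_x$ with $|\psi_x|=1$, and put
$\tilde\psi_x:=\psi_x|g_x|/(mg_x)$. Since $|m|=1$, we have $|\tilde\psi_x|=1$ and
\begin{equation}\label{eq:rotation}
|\psi_x-\tilde\psi_x|=\big|g_x/|g_x|-\bar m\big|\ge\im m .
\end{equation}
The left-hand side of \eqref{eq:phi} is $f_x\tilde\psi_x/|g_x|$. Multiply
\eqref{eq:phi} by $f_x/\tilde\psi_x$, take the real part, and sum over $x$. Using
\eqref{eq:schurtest}, we obtain
\begin{equation}\label{eq:energy}
\frac12\sum_{x,y\in\Lambda_0}S_{xy}f_xf_y|\psi_y-\tilde\psi_x|^2
\le\sum_{x\in\Lambda_0}f_x|e_x| .
\end{equation}

Partition $\Lambda_0$ into boxes $Q$ with sides between $W/2$ and $W$. Put
$f_Q:=n^{-1}\sum_{x\in Q}f_x$ and $\Theta^2:=\sum_Qf_Q^2$. Let $x$ and $y$ be
independent samples from $Q$, with probabilities proportional to $f$. Then
\[
\E|\psi_y-\tilde\psi_x|^2
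=\operatorname{Var}\psi_x+\operatorname{Var}\tilde\psi_x+|\E(\psi_x-\tilde\psi_x)|^2
\ge\tfrac12\E|\psi_x-\tilde\psi_x|^2 .
\]
We have $S_{xy}\ge(Kn)^{-1}$ on $Q\times Q$. So by \eqref{eq:rotation}, the
left-hand side of \eqref{eq:energy} is at least $(4K)^{-1}(\im m)^2n\Theta^2$. On
the other hand, $S_{xy}\le C/n$, and each box is coupled to a bounded number of
boxes. By \eqref{eq:e} and the Cauchy--Schwarz inequality, the right-hand side is
at most
\[
C\vartheta n\Theta^2+C_\vartheta n(\delta+n^{-1})\Theta .
\]
For small enough $\vartheta$ we deduce that $\Theta\le C(\delta+n^{-1})$. This
proves the lemma, since $\chi=1$ on $B$ and $B$ meets a bounded number of boxes.
\end{proof}

We call a block $B$ \emph{interior} if $\Lambda\subset\Gamma$ and the rows of $A$
indexed by $\Lambda$ vanish. If $\cH=H$, every block is interior.

\begin{proposition}\label{prop:rough}
If $B$ is interior and $|E|\le2-\tau$, then $s_E$ satisfies \eqref{eq:rough} with
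$m=m(E)$.
\end{proposition}

\begin{proof}
Write $\Sigma_\Lambda(\cH-E)=H_\Lambda+A'-E$. The self-adjoint matrix $A'$ may be
very large. However, its rows indexed by $\Lambda_0$ vanish, and it is independent
of the corresponding rows of $H$. Given $\zeta\in\C_+$ with $|\zeta|\le1$, define
for $w\in\C_+$
\[
\mathcal G(w):=(H_\Lambda+A'-E-w-\zeta\one_B)^{-1},\qquad
f(w):=\frac1n\tr\one_B\mathcal G(w).
\]
The function $f$ is rational and bounded by $1/\im\zeta$, and $f(0)=s_E(n\zeta)$.

\emph{Step 1: the value at $w=\ii\eta_0$, where $\eta_0:=n^{-1/5}$.} Let
$x\in\Lambda_0$. Let $\mathcal G^{(x)}$ be the corresponding inverse with row and
column $x$ removed, extended by zero. Schur's formula reads
\[
-\frac1{\mathcal G_{xx}}=E+\ii\eta_0+\zeta\one(x\in B)-H_{xx}
+\sum_{y,y'}H_{xy}\mathcal G^{(x)}_{yy'}H_{y'x}.
\]
Only $O(n)$ sites contribute to the sum, and $\|\mathcal G^{(x)}\|\le1/\eta_0$. By
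the standard moment bounds for quadratic forms in independent variables (see
\cite{BK}), the sum equals
\[
\sum_yS_{xy}\mathcal G^{(x)}_{yy}+O_\prec(n^{-1/2}/\eta_0).
\]
The matrix $\mathcal G-\mathcal G^{(x)}$ has rank one and norm at most $2/\eta_0$.
Replacing $\mathcal G^{(x)}_{yy}$ by $\mathcal G_{yy}$ therefore costs
$O(1/(n\eta_0))$. Thus $g_x:=\mathcal G_{xx}$ solves the equation in
\eqref{eq:qve} with
\[
z_x=E+\ii\eta_0+\zeta\one(x\in B)+O_\prec(n^{-3/10}).
\]
Since $|\Lambda|\prec n$, the hypotheses of Lemma \ref{lem:stab} hold with high
probability for $\delta=|\zeta|+2\eta_0$. Hence
\begin{equation}\label{eq:step1}
f(\ii\eta_0)-m(E)\prec|\zeta|+\eta_0 .
\end{equation}

\emph{Step 2: removal of $\eta_0$.} The function
$h(w):=n^{-1}\im\tr\mathcal G(w)$ is nonnegative and harmonic. By \eqref{eq:ward},
\[
|f'(w)|\le n^{-1}\|\one_B\mathcal G\|_{\HS}\|\mathcal G\one_B\|_{\HS}
\le h(w)/\im\zeta .
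\]
Let $r:=n^{-1/10}$. For $\eps>0$ the Poisson formula gives
$\int_{-r}^rh(t+\ii\eps)\,\dd t\le2\pi rh(\ii r+\ii\eps)$. Letting
$\eps\downarrow0$, we get $|f(t)-f(0)|\le2\pi rh(\ii r)/\im\zeta$ for
$t\in[-r,r]$. Therefore
\[
|f(\ii\eta_0)-f(0)|\le\int P_{\eta_0}(t)|f(t)-f(0)|\,\dd t
\le\frac C{\im\zeta}\Big(rh(\ii r)+\frac{\eta_0}r\Big).
\]
Now $\mathcal G(\ii r)$ is the restriction of
$(\cH-E-\ii r\one_\Lambda-\zeta\one_B)^{-1}$ to $\Lambda$. Cover $\Lambda$ by
$O((\log n)^{2d})$ blocks contained in it. Lemma \ref{lem:wegner} (i) then gives
$h(\ii r)\prec1$. So $f(\ii\eta_0)-f(0)\prec n^{-1/10}/\im\zeta$, and the claim
follows from \eqref{eq:step1}.
\end{proof}

\subsection{Proof of the local law}
Theorem \ref{thm:mf} now gives information about $\alpha(\ii/R)$, whereas we need
$\alpha(0)$. In the localized phase these two random variables are not close. We
show that their weighted expectations are.

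\begin{proposition}\label{prop:weighted}
Let $B$ be interior, $|E_0|\le2-\tau$, $0<\eta\le n^{-1/2}$, and
$R\in[2,n^{c_0}]$. Fix $q>1$. Let $\Psi\ge0$ be a weight, and let
$\Phi(V,\omega)$ be bounded and continuous in $V$. Put
\[
\Phi_t:=\Phi(V-t/n,\omega),\qquad\Upsilon:=\Psi'+\sup_{|t|\le1}|\Phi_t-\Psi| .
\]
Then
\[
\E\big[(\alpha(0)-\pi\varrho(E_0))\Phi\big]
\prec\mathcal E_1:=R^{-1/2}\|\Psi\|_q+R^{C_0}\|\Upsilon\|_q .
\]
\end{proposition}

\begin{proof}
Let $\kappa:=1/R$, and consider the last integral in \eqref{eq:twopoisson}. For
$|E-E_0|\le n^{-1/4}$ we apply Theorem \ref{thm:mf} (ii). Its hypothesis holds by
Proposition \ref{prop:rough}, with $\tau/2$ in place of $\tau$. The remaining
energies have Poisson measure at most $n^{-1/4}\le R^{-3}$, and there
$\im s_E(\ii\kappa)\prec R$. Since $\varrho$ is Lipschitz in the bulk, we obtain
\begin{equation}\label{eq:kappa}
\E[\alpha(\ii\kappa)\Psi]=\pi\varrho(E_0)\E\Psi+O_\prec(\mathcal E_1).
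\end{equation}

By Lemma \ref{lem:force} (ii), $\E[\alpha(0)\Phi]=\E[\alpha(t)\Phi_t\cL_t]$.
Integrate this against $P_\kappa$ over $[-1,1]$, and put
$\iota:=\int_{-1}^1P_\kappa=1-O(\kappa)\ge1/2$. The result is
\begin{multline*}
\iota\,\E[\alpha(0)\Phi]-\E[\alpha(\ii\kappa)\Psi]
=\E\int_{-1}^1P_\kappa(t)\alpha(t)(\Phi_t-\Psi)\cL_t\,\dd t\\
+\E\,\Psi\int_{-1}^1P_\kappa(t)\alpha(t)(\cL_t-1)\,\dd t
-\E\,\Psi\int_{|t|>1}P_\kappa(t)\alpha(t)\,\dd t .
\end{multline*}
The first term on the right is $O_\prec(R\|\Upsilon\|_q)$, because
$\alpha(\ii\kappa)\prec R$. The third is $O_\prec(\kappa\|\Psi\|_q)$, because
$P_\kappa\le2\kappa P_1$ outside $[-1,1]$. For the second term we use
\[
|t|P_\kappa(t)\le\sqrt\kappa\,(P_\kappa(t)+2P_1(t))\qquad(|t|\le1).
\]
This bounds it by $\sqrt\kappa\,\E[\cL\Psi(\alpha(\ii\kappa)+2\alpha(\ii))]$. Now
$\Psi\ge0$, and $\cL\le n^\eps$ with high probability for each $\eps>0$. So by
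\eqref{eq:kappa} the last expectation is $O_\prec(\|\Psi\|_q+\mathcal E_1)$. All
three terms are therefore $O_\prec(\mathcal E_1)$. We conclude using
\eqref{eq:kappa} and $|\E\Psi-\E\Phi|\le\|\Upsilon\|_q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law} (i)]
Take $\Phi=\Psi=1$ and $R=n^{c_0}$. Integrate over $E_0\in I$ and let
$\eta\downarrow0$. For every interior block and every interval
$I\subset[-2+\tau,2-\tau]$, we get
\begin{equation}\label{eq:dos}
\E\tr\one_B1_I(\cH)=n\int_I\varrho(E)\,\dd E+O\big(n^{1-c_0/3}|I|\big).
\end{equation}
There are $N$ blocks, and each site lies in exactly $n$ of them. Summing
\eqref{eq:dos} over all blocks, with $\cH=H$, proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law} (ii)]
Let $\cH=H$, $|E_0|\le2-\tau$, and $N^{-1}\le\eta\le n^{-1/2}$. We first show that
\begin{equation}\label{eq:imlaw}
\Delta:=\frac1N\im\tr(H-z)^{-1}-\pi\varrho(E_0)\prec\min(n,N\eta)^{-c_0/2}.
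\end{equation}
Fix a block $B$ and put $\Delta(\zeta):=N^{-1}\im\tr G(\zeta)-\pi\varrho(E_0)$. By
\eqref{eq:ward}, the trace norm of $\one_BG(\zeta)^2\one_B$ is at most
$n\alpha(\zeta)/\eta$. Hence $\Delta(\ii)$ is a weight, and
\[
(\Delta(\ii))'\le\frac{\alpha(\ii)}{N\eta},\qquad
\Big|\frac{\dd}{\dd t}\Delta(t)\Big|\le\frac{\alpha(t)}{N\eta}\quad(t\in\R).
\]
Since $\Delta(\ii)=\int P_1(t)\Delta(t)\,\dd t$, it follows that
\[
\mathcal D:=(\Delta(\ii))'+\sup_{|t|\le1}|\Delta(t)-\Delta(\ii)|
\le\frac C{N\eta}\int\frac{\alpha(t)}{1+|t|}\,\dd t
\le\frac C{N\eta}\sum_{l\ge0}\alpha(\ii2^l)\prec\frac1{N\eta}.
\]
In the last step we used $\alpha(\ii2^l)\prec1$ for $2^l\le n$, and
$\alpha(\ii2^l)\le n2^{-l}$ otherwise.

Fix $p\ge3$, and let $q:=p/(p-1)$ and $M:=\|\Delta\|_p+(N\eta)^{-1}$. For either
sign, apply Proposition \ref{prop:weighted} with
\[
\Phi=(\pm\Delta)_+^{p-1},\qquad\Psi=(\pm\Delta(\ii))_+^{p-1}.
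\]
We have $\Psi\le(|\Delta|+\mathcal D)^{p-1}$ and
$\Upsilon\le C_p\mathcal D(|\Delta|+\mathcal D)^{p-2}$. So
$\|\Psi\|_q\prec M^{p-1}$ and $\|\Upsilon\|_q\prec M^{p-2}/(N\eta)$. The variable
$\Phi$ does not depend on $B$, and the average of $\alpha(0)-\pi\varrho(E_0)$ over
all blocks is $\Delta$. Averaging over $B$ and combining the two signs, we obtain
\[
\E|\Delta|^p\prec R^{-1/2}M^{p-1}+\frac{R^{C_0}}{N\eta}M^{p-2}.
\]
Therefore $M\prec R^{-1/2}+(R^{C_0}/(N\eta))^{1/2}$. Since $c_0(C_0+1)\le1$, the
choice $R=\max\{2,\min(n,N\eta)^{c_0}\}$ gives \eqref{eq:imlaw}.

Now let $I$ have length in $[N^{-1},n^{-1/2}]$. Put $r:=\min(n,N|I|)$,
$\eta:=r^{-1/2}|I|$, and $\eta':=r^{-1/4}|I|$. For all $\lambda\in\R$,
\[
\Big|1_I(\lambda)-\int_IP_\eta(\lambda-E)\,\dd E\Big|
\le C\eta'\sum_{E\in\partial I}\big(P_{\eta'}(\lambda-E)+P_{|I|}(\lambda-E)\big).
\]
One checks this separately for $\dist(\lambda,\partial I)$ below $\eta'$, between
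$\eta'$ and $|I|$, and above $|I|$. Sum over the eigenvalues of $H$, and use
\eqref{eq:imlaw} on the three scales $\eta$, $\eta'$ and $|I|$. This gives
\[
\cN(I)-N\int_I\varrho(E)\,\dd E\prec r^{-c_0/4}N|I| .
\]
A longer interval is a disjoint union of intervals with lengths in
$[n^{-1/2}/2,n^{-1/2}]$. For each of these $r\ge n^{1/2}/2$. The theorem follows
with $c=c_0/8$.
\end{proof}

\section{Proof of Theorem \ref{thm:poisson}}\label{sec:poisson}

In this section $d=1$, so that $n=W$ and $N=L$. For an arc $J\subset\T$, we write
$\cN_J(I)$ for the number of eigenvalues of $H_J$ in $I$. If $|J|\ge W$, then $J$
is covered by at most $2|J|/W$ blocks contained in it. Lemma \ref{lem:wegner} (ii)
therefore gives
\begin{equation}\label{eq:wegnerJ}
\E\,\cN_J(I)\prec|J||I| .
\end{equation}
The same bound holds after adding any deterministic self-adjoint matrix to $H_J$.

\subsection{A Minami-type estimate}
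We begin with level repulsion in a single block.

\begin{lemma}\label{lem:repulsion}
Under Assumption \ref{ass:mf},
\[
\E\sum_{i<n}\frac{\one(|\mu_i|\le1)}{\mu_{i+1}-\mu_i}\prec1 .
\]
\end{lemma}

\begin{proof}
Fix $\phi\in C^\infty(\R)$ with $1_{[-1,1]}\le\phi\le1_{[-2,2]}$. For given $i$,
apply \eqref{eq:ibp} with $F_j=\phi(\mu_i)\phi(\mu_j)\one(j\le i)$. This gives
\begin{multline*}
\beta\,\E\,\phi(\mu_i)\sum_{j\le i<k}\frac{\phi(\mu_j)}{\mu_k-\mu_j}
=\E\,\phi(\mu_i)\bigg(\phi'(\mu_i)
+\sum_{j\le i}\big(\phi'(\mu_j)-\beta\xi_j\phi(\mu_j)\big)\\
+\beta\sum_{j<k\le i}\frac{\phi(\mu_j)-\phi(\mu_k)}{\mu_j-\mu_k}\bigg).
\end{multline*}
The divided difference is bounded by $C|\mu_j-\ii|^{-1}|\mu_k-\ii|^{-1}$. So the
large parenthesis is bounded by $C(1+\|\Xi\|)(1+\sigma_1(\ii))^2$. All terms on the
left are nonnegative, and we keep the one with $(j,k)=(i,i+1)$. Now sum over $i$
and use Lemma \ref{lem:apriori}.
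\end{proof}

\begin{lemma}\label{lem:minami}
Let $J$ be an arc with $|J|\ge W$, and let $I$ be an interval with $|J||I|\le1$.
Then
\[
\E(\cN_J(I)-1)_+\prec|J||I|\big(\sqrt{|J||I|}+W^{-1}\big).
\]
\end{lemma}

\begin{proof}
Let $B\subset J$ be a block. Let $\lambda_1(t)\le\lambda_2(t)\le\cdots$ be the
eigenvalues of $H_J-t\one_B/n$, with normalized eigenvectors $\psi_k(t)$. Put
\[
Y_B(t):=\sum_k|\one_B\psi_k(t)|^2\,\one\big(\lambda_k(t),\lambda_{k+1}(t)\in I\big).
\]
The sum of $Y_B(0)$ over blocks that cover $J$ is at least $(\cN_J(I)-1)_+$. So it
suffices to prove
\begin{equation}\label{eq:YB}
\E Y_B(0)\prec n|I|(\delta+n^{-1}),\qquad\delta:=\sqrt{|J||I|}.
\end{equation}

Each $\lambda_k$ is Lipschitz and nonincreasing, with
$-n\lambda_k'(t)=|\one_B\psi_k(t)|^2$ for almost every $t$. By Lemma
\ref{lem:force} (ii) and the substitution $E'=\lambda_k(t)$,
\begin{equation}\label{eq:area}
\E Y_B(0)\le\E\Big[(1+\cL)\int_{-1}^1Y_B(t)\,\dd t\Big]
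=n\int_I\E\big[(1+\cL)\,\mathcal C(E')\big]\,\dd E' .
\end{equation}
Here $\mathcal C(E')$ is the number of pairs $(k,t)$ with $|t|\le1$,
$\lambda_k(t)=E'$ and $\lambda_{k+1}(t)\in I$.

Fix $E'\in I$, and let $\mu_1<\dots<\mu_n$ be the eigenvalues of
$n\Sigma_B(H_J-E')$. The number $E'$ is an eigenvalue of $H_J-t\one_B/n$ exactly
when $t$ is one of the $\mu_i$, and it is then simple. Thus the pairs counted by
$\mathcal C(E')$ have the form $(k,\mu_i)$ with distinct $i$. In particular,
$\mathcal C(E')\le n$.

Consider such a pair for which $(\mu_i,\mu_i+\delta]$ contains no $\mu_j$. At
$t=\mu_i$, the eigenvalue $\lambda_{k+1}(t)$ lies in $I$ and is larger than $E'$.
It is nonincreasing, and it cannot reach $E'$ for $t\in(\mu_i,\mu_i+\delta]$. Hence
it stays in $I$ for these $t$. The intervals $(\mu_i,\mu_i+\delta]$ that arise in
this way are disjoint. Therefore
\[
\mathcal C(E')\le\#\{i<n:|\mu_i|\le1,\ \mu_{i+1}-\mu_i\le\delta\}
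+\frac1\delta\int_{-1}^2\#\{k:\lambda_k(t)\in I\}\,\dd t .
\]
Lemma \ref{lem:repulsion} and \eqref{eq:wegnerJ} give
$\E\,\mathcal C(E')\prec\delta+|J||I|/\delta=2\delta$. Since $\mathcal C(E')\le n$,
and $\cL\le n^\eps$ with high probability for each $\eps>0$, the bound
\eqref{eq:YB} follows from \eqref{eq:area}.
\end{proof}

\subsection{Decoupling and conclusion}
Let $H$ be as in Theorem \ref{thm:poisson}. It satisfies Assumption \ref{ass:band}
after an adjustment of $K$. Let $J$ be an arc whose length is a multiple of $W$ and
at most $N/2$. Then $H_J$ is block tridiagonal with $W\times W$ blocks. The
rescaled entries of its diagonal blocks have a bounded density whose logarithm has
bounded second derivative. (The bound $|U''|\le K$ implies
$e^{-U}\le\sqrt{K/2\pi}$.) The fractional moment bound of Drogin therefore applies,
and we use it in the following form.

\begin{proposition}[\cite{Dro}]\label{prop:loc}
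There are constants $\vartheta\in(0,1)$ and $c,C>0$, depending only on the law of
the $\chi_{xy}$, such that for all arcs $J$ as above, all $E'\in[-2,2]$, and all
$x,y\in J$,
\[
\E\big|(H_J-E')^{-1}_{xy}\big|^\vartheta\le CW^Ce^{-c|x-y|/W^2}.
\]
\end{proposition}

Let $k:=\lceil W^{\tau/2}\rceil$, and let $\ell$ be the smallest multiple of $W$
that exceeds $NW^{-\tau}$. Our assumptions on $W$ give
\[
k\to\infty,\qquad k\ell/N=O(W^{-\tau/2}),\qquad\ell/W^2\ge N^\tau .
\]
Partition $\T$ into consecutive arcs $C_1,O_1,\dots,C_{2k},O_{2k}$. All $O_j$ have
length $\ell$, and so do the $C_j$ with $j$ even. The $C_j$ with $j$ odd have
lengths differing by at most one. Put $J_j:=O_{j-1}\cup C_j\cup O_j$, with indices
taken modulo $2k$. The arcs $J_j$ with $j$ odd are disjoint and have length
$(1+o(1))N/k$.

\begin{lemma}\label{lem:decouple}
For each $E'\in[-2,2]$, the identity
\[
\nu(H-E')=\sum_{j=1}^{2k}\nu(H_{J_j}-E')-\sum_{j=1}^{2k}\nu(H_{O_j}-E')
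\]
holds with probability $1-o(1)$, uniformly in $E'$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the Schur complement of $H-E'$ onto $\bigcup_jC_j$. The matrix $H$
couples only neighbouring arcs of the partition. So the $j$th diagonal block of
$\Sigma$ is $\Sigma^{(j)}:=\Sigma_{C_j}(H_{J_j}-E')$. By \eqref{eq:inertia},
\begin{align*}
\nu(H-E')&=\nu(\Sigma)+\sum_j\nu(H_{O_j}-E'),\\
\nu(H_{J_j}-E')&=\nu(\Sigma^{(j)})+\nu(H_{O_{j-1}}-E')+\nu(H_{O_j}-E').
\end{align*}
It remains to show that $\nu(\Sigma)=\sum_j\nu(\Sigma^{(j)})$ with probability
$1-o(1)$.

By \eqref{eq:wegnerJ}, with probability $1-o(1)$ we have for all $j$
\[
\|(\Sigma^{(j)})^{-1}\|\le\|(H_{J_j}-E')^{-1}\|\le N^2 .
\]
The nonzero off-diagonal blocks of $\Sigma$ are
$-H_{C_jO_j}(H_{O_j}-E')^{-1}H_{O_jC_{j+1}}$ and their adjoints. They involve only
entries $(H_{O_j}-E')^{-1}_{xy}$ with $|x-y|\ge\ell-2W$. By Proposition
\ref{prop:loc}, Markov's inequality and a union bound, all these entries are at
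most $N^{-20}$ in absolute value with probability $1-o(1)$. Also, all entries of
$H$ are at most $N$ in absolute value with probability $1-o(1)$. On these events
$\|\Sigma-\bigoplus_j\Sigma^{(j)}\|<N^{-2}$. The two matrices then have the same
number of negative eigenvalues.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
Fix a bounded interval $I_0$, and let $I:=E+I_0/(N\varrho(E))$. By
\eqref{eq:wegnerJ},
\[
\E\Big[\sum_j\cN_{O_j}(I)+\sum_{j\text{ even}}\cN_{J_j}(I)\Big]
\prec\frac{k\ell}N=O(W^{-\tau/2}).
\]
Applying Lemma \ref{lem:decouple} at the two endpoints of $I$, we deduce that
\begin{equation}\label{eq:superposition}
\cN(I)=\sum_{j\text{ odd}}\cN_{J_j}(I)\qquad\text{with probability }1-o(1).
\end{equation}
The matrices $H_{J_j}$ with $j$ odd are independent. By \eqref{eq:wegnerJ} and
Lemma \ref{lem:minami},
\begin{equation}\label{eq:null}
\max_{j\text{ odd}}\E\,\cN_{J_j}(I)\prec k^{-1},\qquad
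\sum_{j\text{ odd}}\E(\cN_{J_j}(I)-1)_+\prec k^{-1/2}+W^{-1}.
\end{equation}
Both left-hand sides tend to zero, because $k\ge W^{\tau/2}$.

Apart from $O(W(\log W)^2)$ sites near its ends, each $J_j$ is a disjoint union of
blocks that are interior for $\Gamma=J_j$ and $A=0$. We use \eqref{eq:dos} on these
blocks, and Lemma \ref{lem:wegner} (ii) near the ends. This gives
\begin{equation}\label{eq:intensity}
\sum_{j\text{ odd}}\E\,\cN_{J_j}(I)
=(1+o(1))\,N\int_I\varrho(E')\,\dd E'+O_\prec(kW/N)\longrightarrow|I_0| .
\end{equation}
By \eqref{eq:null} and \eqref{eq:intensity}, the rescaled spectra of the $H_{J_j}$
with $j$ odd form a uniformly negligible array of independent point processes, and
\[
\sum_{j\text{ odd}}\mathbb P(\cN_{J_j}(I)\ge1)\to|I_0|,\qquad
\sum_{j\text{ odd}}\mathbb P(\cN_{J_j}(I)\ge2)\to0
\]
for every bounded interval $I_0$. By the theorem of Grigelionis
\cite[Section 11.2]{DVJ}, the superposition of such an array converges to the
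Poisson process of intensity one. The identity \eqref{eq:superposition} holds
simultaneously for any finite collection of intervals $I_0$. Hence the rescaled
spectrum of $H$ has the same limit.
\end{proof}

\end{document}
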